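\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question}{Question $\star$}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\g}{\mathfrak g}
\newcommand{\Jb}{\overline J}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Mbargn}{\overline{\mathcal M}_{g,n}}

\title{Minimal models of Jacobian fibrations with planar singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
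We classify the relative minimal models of the Jacobian of a locally versal family of reduced curves with arbitrary planar singularities. They are exactly the V-compactified Jacobians. The models are not assumed to be projective, flat, or even schemes.

The same classification holds for reduced plane curves, and for the reduced spectral curves of sufficiently twisted Hitchin systems. In these two cases the moduli space of semistable sheaves is the only minimal model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fava \cite{Fa}, building on Pagani--Tommasi \cite{PT} and Viviani \cite{Vi}, classified the fine compactified universal Jacobians over $\Mbargn$. Each is given by integers attached to curves with two components, subject to inequalities attached to curves with three. We show that the same data govern the birational geometry of Jacobian fibrations, also when the curves are far from nodal. The problem is the following.

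\begin{question}
Is every minimal model of a Jacobian fibration a moduli space of sheaves?
\end{question}

We work over $\mathbb C$. Let $S$ be a smooth variety, and let $\pi\colon C\to S$ be a flat projective family of connected reduced curves of genus $g\geq1$ with planar singularities. We call it \emph{admissible} in each of the following cases.
\begin{itemize}
\item[(V)] The family is \emph{locally versal}: the map $T_sS\to\bigoplus_pT^1_{C_s,p}$ is onto for each closed point $s$.
\item[(P)] It is the family of all reduced curves of degree $d$ in $Z=\PP^2$.
\item[(H)] It is the family of all reduced spectral curves of degree $d$ in the total space $Z$ of a line bundle $L$ on a smooth projective curve $\Sigma$, where $L\otimes K_\Sigma^{-1}$ is globally generated of degree at least $3$.
\end{itemize}

Fix $\chi\in\ZZ$, and let $J$ parametrise the line bundles of Euler characteristic $\chi$ on the smooth fibres. A \emph{compactification} is a normal algebraic space $X$, proper over $S$, with a birational $S$-map to $J$. Maps between compactifications are required to respect these birational maps. We call $X$ a \emph{minimal model} if it has canonical singularities and $K_X$ is nef over $S$.

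Fava, Pagani and Viviani \cite{FPV1} attach a moduli space of sheaves $\Jb(\s)$ to each V-stability condition $\s$ (Definition~\ref{def:V}). Let $G\to S$ be the generalised Jacobian, which parametrises line bundles of multidegree zero.

\begin{mainthm}\label{thmA}
Let $C/S$ be admissible. For a compactification $X$ the following are equivalent.
\begin{enumerate}
\item $X\cong\Jb(\s)$ for a V-stability condition $\s$.
\item $X\to S$ is flat with reduced fibres, and the action of $G$ extends to $X$.
\item $X$ is a minimal model.
\end{enumerate}
In this case $X$ determines, and is determined by, the integers $\s_Y$ with $Y\cdot Y^c\geq2$. It is smooth if and only if none of these subcurves $Y$ is degenerate.
\end{mainthm}

The statement is local in the smooth topology in case (V). It therefore applies to representable compactifications over the stack of all reduced connected curves with planar singularities, and over $\Mbargn$. In the other two cases the stability conditions can be listed.

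\begin{mainthm}\label{thmB}
In cases \textup{(P)} and \textup{(H)} there is exactly one minimal model. It is the moduli space of semistable sheaves, respectively of semistable $L$-twisted Higgs bundles, restricted to $S$. If $\gcd(d,\chi)=1$, it is smooth. Otherwise it has no crepant resolution, even among algebraic spaces.
\end{mainthm}

For nodal curves, the smoothable \emph{modular} compactifications were classified in \cite{PT,Vi,Fa,FPV2,FPV3}. Open Question~(3) of \cite{FPV1} asks in what sense V-compactified Jacobians form a complete theory for worse singularities, such as planar ones. Theorem~\ref{thmA} gives an answer that does not presuppose modularity.

Projective models can be compared through their section rings. Viviani \cite{Vi2} uses this to show that the projective compactified universal Jacobians are the classical ones. Bayer and Macr\`i \cite{BM} prove that the smooth projective $K$-trivial models of a moduli space of sheaves on a K3 surface are again moduli spaces. These arguments start from an ample class, which in our setting need not exist, by \cite{Vi2}. Feusi and Molcho \cite{FM} study equivariant log smooth compactifications for nodal curves. Beyond nodes there is no such toroidal structure, and a fibre may contain infinitely many $G$-orbits.

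Our proof has three steps.
\begin{itemize}
\item We construct a nondegenerate $2$-form on an enlargement of $X$, and use it to control the fibres of $X\to S$. The form need not be closed. This step borrows Mumford's trace forms \cite{Mu}, the framings of \cite{Mar}, and ideas of Matsushita \cite{Mat} and Kaledin \cite{Ka}.
\item We show that birational maps between minimal models are controlled by nodal curves with two components. The dimension count is modelled on Ng\^o's support theorem \cite{Ngo} and on the Ionescu--Wi\'sniewski inequality \cite{Wi}.
\item We recover a stability condition from nodal curves with two and three components.
\end{itemize}
We do not treat non-reduced curves, linear systems on K3 surfaces, or the case $L=K_\Sigma$.

\section{Curves, stability conditions and minimal models}

\subsection{Families of curves}

From now on $C/S$ is admissible and $n=\dim S$. Let $\mathrm{TF}$ be the stack of rank $1$ torsion-free sheaves of characteristic $\chi$ on the fibres. Write $\omega=\omega_{C/S}$ and $\g=\operatorname{Lie}G$.

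For a closed point $s$, let $\gamma$ be the number of components of $C_s$ and $\Delta$ its total delta invariant. Then $G_s$ is an extension of an abelian variety $A_s$ by an affine group of dimension $\delta=\Delta-\gamma+1$. A \emph{vine curve} is a nodal curve with two components, both smooth. Let $\VV_r\to S$ parametrise the ordered decompositions of a fibre into $r$ connected subcurves without common components.

\begin{lemma}\label{lem:family}
The following hold.
\begin{enumerate}
\item[(i)] $C$ and $\mathrm{TF}$ are smooth.
\item[(ii)] Let $s$ be a general point of a subvariety of $S$ of codimension $c$. Then $c\geq\Delta$, with equality only if $C_s$ is nodal. If $c=\Delta+1$, the unipotent part of $G_s$ has dimension at most $1$. The nodes of any nodal fibre are smoothed independently.
\item[(iii)] $\VV_r$ is smooth, and the nodal curves with $r$ smooth components are dense in it.
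\item[(iv)] \'Etale locally on $S$ there are disjoint smooth sections $p_1,\dots,p_m$ that meet every component of every fibre and have the following property. Set $D=\sum p_j$. After base change to some $S\times\Af^a$, there is a section $\alpha$ of $\pi^*\Omega_S\otimes\omega(D)$ that induces a surjection $T_S\to\pi_*\omega(D)$ and, locally on $C\setminus D$, is the image of a regular $2$-form on $C$.
\end{enumerate}
\end{lemma}

The map $\Omega^2_C\to\pi^*\Omega_S\otimes\omega$ used in (iv) is the natural one on the smooth locus of $\pi$. It extends to $C$ because the complement has codimension two.

\begin{proof}
(i) In case (V), the local equations show that $C$ is smooth, and $\mathrm{TF}$ is smooth by \cite[Sections A, B]{FGS}. In the other cases the linear system has no base points. Moreover $\operatorname{Ext}^2_Z(I,I)=\operatorname{Hom}(I,I\otimes K_Z)^\vee=0$, since $K_Z$ is negative on every component.

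(ii) We use the following facts from \cite{DH}. First-order equisingular deformations lie in the equisingular ideal, which is contained in the conductor. Its colength in the conductor is $0$ only for a node, and is $1$ only for a cusp, a tacnode or an ordinary triple point. Each of the last three contributes $1$ to the unipotent dimension.

In case (V) the assertions follow at once. In the other cases $T_sS=H^0(C_s,\omega\otimes K_Z^{-1})$. It suffices to show that an ideal $\mathfrak a$ of colength at most $2$ in the conductor imposes independent conditions. By duality this amounts to $\operatorname{Hom}(\mathfrak a,K_Z|_{C_s})=0$. Now $\mathfrak a^\vee/\widetilde\OO$ has length at most $2$, where $\widetilde\OO$ is the normalisation. It is therefore killed by the product of the equations of two lines, respectively two fibres of $Z\to\Sigma$, containing no component of $C_s$. Multiplying a homomorphism by this product gives a section of a negative line bundle on the normalisation, so the homomorphism is zero.

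(iii) In case (V), a decomposition is given at each singular point by a factorisation $F=F_1\cdots F_r$ of the local equation. The factors deform without obstruction, and versality realises all their deformations over $S$. Adding general constants makes them smooth and transverse, with no triple points. In the other cases $\VV_r$ is a union of open subsets of products of linear systems, and Bertini's theorem applies.

(iv) In cases (P) and (H), take a nowhere vanishing $2$-form on $Z$ with poles on an anticanonical divisor transverse to the given fibre $C_o$. Pull it back to $C$. The induced map $T_oS\to H^0(\omega_{C_o}(D))$ is the adjunction isomorphism.

In case (V), choose $D$ with $H^1(C_o,\Omega_{C_o}(D))=0$. At a singular point with local equation $F(x,y,s)=0$, the form $dx\wedge dy$ maps to
\[
\pm\sum_i\frac{\partial F}{\partial s_i}\,ds_i\otimes\frac{dx}{F_y}.
\]
The cokernel of $\Omega_{C/S}\to\omega$ is finite over $S$, with fibre $\bigoplus_pT^1_{C_o,p}$ at $o$. Also, $\pi^*\Omega_S\otimes\Omega_{C/S}$ maps into the image of $\Omega_C^2$. The vanishing of $H^1$ thus gives a section $\alpha$, locally the image of a $2$-form, for which
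\[
T_oS\to H^0(\omega_{C_o}(D))\to\bigoplus_pT^1_{C_o,p}
\]
is the Kodaira--Spencer map, which is onto. Choose $\theta_1,\dots,\theta_a\in H^0(C,\Omega_{C/S}(D))$ spanning the kernel of the second arrow. Then $\alpha+\sum d\lambda_k\otimes\theta_k$ has the required properties near $o$, where the $\lambda_k$ are coordinates on $\Af^a$.
\end{proof}

A \emph{chart} is an affine \'etale neighbourhood as in (iv), with \'etale coordinates $s_1,\dots,s_n$ and with $\g$ free. We denote it again by $S$ and shrink it freely.

\subsection{V-compactified Jacobians}

A subcurve $Y$ of a fibre is \emph{biconnected} if both $Y$ and its complementary subcurve $Y^c$ are nonempty and connected. Such subcurves are the points of $\VV_2$.

\begin{definition}[\cite{FPV1}]\label{def:V}
A \emph{V-stability condition} is a locally constant function $\VV_2\to\ZZ$, $Y\mapsto\s_Y$, with the following two properties.
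\begin{enumerate}
\item $\s_Y+\s_{Y^c}-\chi\in\{0,1\}$. We call $Y$ \emph{degenerate} if the value is $0$.
\item Suppose a fibre is decomposed into biconnected subcurves $Y_1,Y_2,Y_3$, and set $r=\sum\s_{Y_i}-\chi$. Then either none of them is degenerate and $r\in\{1,2\}$, or exactly one is and $r=1$, or all are and $r=0$.
\end{enumerate}
\end{definition}

Write $I_Y$ for $I|_Y$ modulo torsion. We use the following results of \cite[Theorems A, B, C]{FPV1}.
\begin{itemize}
\item The inequalities $\chi(I_Y)\geq\s_Y$ define an open substack of $\mathrm{TF}$. Its good moduli space $\Jb(\s)$ is proper and flat over $S$, with reduced connected fibres of dimension $g$.
\item If no subcurve is degenerate, $\Jb(\s)$ is called \emph{fine}. It then parametrises simple sheaves, and the line bundles are dense in every fibre. Over a chart it is a scheme.
\item Real weights $\psi_j$ of sum $\chi$ define the \emph{classical} condition $\s_Y=\lceil\sum_{p_j\in Y}\psi_j\rceil$. Its moduli space is locally projective over $S$, and is fine for general weights.
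\end{itemize}
Every simple sheaf belongs to some fine classical compactified Jacobian \cite{MRV}.

The letter $M$ will always denote a fine V-compactified Jacobian over a chart. It is smooth, and it carries a universal sheaf $\mathcal I$, which we normalise along $p_1$. The line bundles form an open set with complement of codimension at least two, on which $\g$ trivialises $T_{M/S}$. So a basis $\xi_1,\dots,\xi_g$ of $\g$ determines a nowhere vanishing volume form $\Omega$ on $M$ with
\begin{equation}\label{eq:vol}
\iota_{\xi_1}\cdots\iota_{\xi_g}\Omega=ds_1\wedge\dots\wedge ds_n.
\end{equation}

\subsection{Minimal models}

The next lemma is standard in spirit. See \cite{Kol,Kim} for group actions on minimal models.

\begin{lemma}\label{lem:small}
Over a chart, a compactification $X$ is a minimal model if and only if $X\dashrightarrow M$ is an isomorphism in codimension one. In that case $X$ and $M$ have the same discrepancies, and $G$ acts on $X$. Moreover $(1)\Rightarrow(2)\Rightarrow(3)$ in Theorem~\ref{thmA}.
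\end{lemma}

\begin{proof}
If $X$ agrees with $M$ in codimension one, then $\Omega$ trivialises $K_X$ and computes the discrepancies of both spaces. So $X$ is a minimal model.

Conversely, let $X$ be a minimal model. By the negativity lemma \cite[Lemma 3.39]{KM}, $K_X$ and $K_M$ have the same pullback to a common resolution. Since $M$ is terminal, every divisor of $X$ is a divisor of $M$. Hence the vector fields in $\g$ extend to $X$. They are tangent to the compact fibres, so their flows are complete. The exponential map of $G$ is a surjective local biholomorphism, and therefore the rational action of $G$ is regular.

It follows that $X$ and $M$ have the same generic fibre. Over the generic point of a divisor of $S$, the curve has at most one node, so the fibre of $M$ is irreducible. This divisor of $M$ must appear on $X$.

The implication $(1)\Rightarrow(2)$ was recalled above, and $\Jb(\s)$ is normal because $\mathrm{TF}$ is smooth. Assume (2). Again the generic fibres agree. Every vertical divisor of $X$ lies over a divisor of $S$ and meets the smooth locus of $X\to S$. Over the corresponding discrete valuation ring, this smooth locus maps equivariantly to the N\'eron model. The latter is the $G$-torsor of line bundles in $M$. So the vertical divisors of $X$ and $M$ coincide.
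\end{proof}

For a Weil divisor $H$ on a minimal model $X$, put
\[
X[H]=\operatorname{Proj}_X\bigoplus_{k\geq0}\OO_X(kH).
\]
The algebra is finitely generated by \cite{BCHM}, applied \'etale locally. Thus $X[H]$ is a minimal model, projective over $X$, on which $H$ is $\QQ$-Cartier and relatively ample.

For $\lambda\in\ZZ^m$ of sum zero, let $D_\lambda$ be the class of $\bigotimes_j(\mathcal I|_{p_j})^{\lambda_j}$ on a fixed $M$. We view it as a Weil divisor class on every minimal model, and we write $\lambda_Y=\sum_{p_j\in Y}\lambda_j$.

\begin{definition}
Let $X$ be a minimal model over a chart.
\begin{enumerate}
\item $X$ is \emph{$D$-factorial} if every $D_\lambda$ is $\QQ$-Cartier.
\item Let $L$ be a line bundle on $C$ of characteristic $\chi$. We say that $X$ \emph{contains the multidegree} of $L$ at $s$ if the birational map $G\cdot L\dashrightarrow X$ is an open immersion near $G_s\cdot L$.
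\end{enumerate}
\end{definition}

By equivariance, the second condition can be checked at a single point of the orbit, and it is open in $s$. Iterating $X\mapsto X[D_\lambda]$ gives a $D$-factorial model that is projective over $X$. The first class used is nef over $X$.

We will also use \emph{rigidity}: in a connected flat family of connected proper varieties mapping to $X$, either all members are contracted to points or none is.

\section{The fibres of a minimal model}

In this section and the next we work over a chart.

\subsection{The abelian part}

Call an irreducible subvariety $\Phi\subset X_s$ \emph{null} if it is dominated by a variety $\Phi'$ such that $H^1(X_s,\QQ)\to H^1(\Phi',\QQ)$ is zero.

\begin{lemma}\label{lem:null}
Let $X$ be a minimal model. The stabilisers of $G_s$ on $X_s$ are affine. If $\Phi$ is null, then it has a dense open subset $\Phi^\circ$ such that $\{h\in G_s:hx\in\Phi^\circ\}$ has finite image in $A_s$ for every $x\in X_s$. In particular
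\[
\dim(G_s\cdot\Phi)\geq\dim\Phi+g-\delta.
\]
\end{lemma}

\begin{proof}
We claim that the image of the map $H^1(X_s,\QQ)\to H^1(G_s,\QQ)$ induced by an orbit contains $H^1(A_s,\QQ)$. This map does not depend on the orbit, since $X_s$ is connected.

Let $\Gamma$ be the normalised graph of $M\dashrightarrow X$. Since $M$ and $X$ have rational singularities, both projections from $\Gamma$ have connected fibres with vanishing $H^1(-,\QQ)$. So $M_s$, $\Gamma_s$ and $X_s$ have the same $H^1$, compatibly with orbit maps. We may therefore take $X=M$ and the orbit of a line bundle.

The class of the inverse determinant of cohomology restricts on this orbit to the pullback of the principal polarisation of $A_s$. Pull this class back by the action, and take its K\"unneth component in $H^1(G_s)\otimes H^1(M_s)$. On the orbit it becomes a nondegenerate tensor in $H^1(A_s)^{\otimes2}$. This proves the claim.

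Take $\Phi^\circ$ inside the image of $\Phi'$. A curve in $\{h:hx\in\Phi^\circ\}$ is dominated by a smooth curve on which $H^1(X_s)$ vanishes. By the claim $H^1(A_s)$ vanishes on it too, so it is contracted in $A_s$. The case of a point gives the statement on stabilisers. Finally, if $A'\subset G_s$ is quasi-finite and dominant over $A_s$, then $A'\times\Phi^\circ\to X_s$ is quasi-finite.
\end{proof}

\subsection{Equidimensionality}

\begin{proposition}\label{prop:equi}
Let $X$ be $D$-factorial and $s$ a closed point. Every component of $X_s$ has dimension $g$ and meets the smooth locus of $X$.
\end{proposition}

\begin{proof}
We may replace $S$ by $S\times\Af^a$, so that the section $\alpha$ of Lemma~\ref{lem:family} exists.

Let $\widehat M\to M$ parametrise sheaves trivialised along $D$. It is a torsor under $T=\mathbb G_m^m/\mathbb G_m$. The generalised Jacobian with modulus $D$ acts on it, with Lie algebra $\widehat\g=(\pi_*\omega(D))^\vee$. We view $\alpha$ as the inclusion of a subbundle $\widehat\g\to\Omega_S$. Call a $2$-form $\sigma$ \emph{adapted} if
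\[
\iota_\xi\sigma=\alpha(\xi)\qquad\text{for all }\xi\in\widehat\g.
\]

\emph{Step 1: adapted forms exist locally on $\widehat M$.}
Take a very positive line bundle $\mathcal L$ on $C$, trivialised along $D$. The maps $I\to\mathcal L$ compatible with the trivialisations form an affine bundle $P\to\widehat M$. Their cokernels define a finite flat family of subschemes of $C\setminus D$, whose general member is reduced.

Near a given member, choose a regular $2$-form $\tau$ on $C$ lifting $\alpha$. Its trace is a regular $2$-form on an open subset of the smooth variety $P$. Move the points of a general member by vertical tangent vectors $v_i$. By Abel's theorem, the framed sheaf moves by the vector $\xi\colon\theta\mapsto-\sum\theta(v_i)$. Writing $\alpha=\sum ds_j\otimes\theta_j$, we get $\sum\iota_{v_i}\tau=\alpha(\xi)$. So the pullback of the trace by a local section of $P$ is adapted.

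Two adapted forms differ by a section of $\OO\otimes\Omega_S^2$. This is clear on the line bundle locus, and extends across codimension two. Hence adapted forms exist over each affine open subset of $M$, and we may take their $T$-invariant parts. The invariant adapted forms thus form a torsor on $M$ under the free sheaf $\OO_M\otimes\Omega_S^2$.

\emph{Step 2: transfer to $X$.}
Let $V\to X$ be \'etale with $V$ affine. Let $W\to V$ be a log resolution with a morphism $p\colon W\to M$. Since $H^1(W,\OO_W)=0$, the pullback of our torsor has a section. This gives an invariant adapted form $\sigma$ on $W\times_M\widehat M$. In local fibre coordinates $z_j$ on $\widehat M$,
\begin{equation}\label{eq:sigma}
\sigma=p^*\sigma_0+\sum h_{ij}\,ds_i\wedge ds_j+\sum d\log z_j\wedge\alpha_j .
\end{equation}
Here the $\alpha_j$ are $1$-forms on $S$, and $\sigma_0$ is a local $2$-form on $M$ that vanishes on the line bundle locus of every fibre.

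Shrinking $V$, choose $N>0$ such that all $ND_\lambda$ are trivial on $V$. Then $V\times T$ is \'etale over $\widehat M/T[N]$ away from codimension two. Its fibre coordinates are $z_j'=u_jz_j^N$, where the divisors of the $u_j$ on $W$ are exceptional over $V$. Choose a basis $\beta_1,\dots,\beta_b$ of a complement to $\alpha(\widehat\g)$ in $\Omega_S$, and put
\[
V^\sharp=V\times T\times\Af^b,\qquad\sigma^\sharp=\sigma+\sum dw_l\wedge\beta_l .
\]
Then $\dim V^\sharp=2n$. On the line bundle locus, contraction with $\sigma^\sharp$ maps the vertical tangent bundle isomorphically onto $\Omega_S$. So $\sigma^\sharp$ is nondegenerate there, and hence on the whole smooth locus of $V^\sharp$. Since $V^\sharp$ is klt, $\sigma^\sharp$ extends regularly to every resolution \cite[Theorem 1.4]{GKKP}.

\emph{Step 3: every subvariety of $W\times T\times\Af^b$ lying over $s$ is isotropic.}
The restriction of $\sigma_0$ to the reduced scheme $M_s$ is a torsion form. In characteristic zero, torsion forms pull back to torsion forms under every morphism \cite[Section 2]{Ke}. So $p^*\sigma_0$ contributes nothing.

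Rewrite \eqref{eq:sigma} in the coordinates $z'_j$. Apart from $p^*\sigma_0$ and from regular terms with a factor in $\Omega_S$, it consists of terms $d\log y_k\wedge\eta_k$. Here the $y_k$ are local equations of exceptional divisors, and $\eta_k\in\Omega_S$. Regularity of $\sigma^\sharp$ forces $\eta_k$ to restrict to zero on $\{y_k=0\}$. Hence
\[
d\log y_k\wedge\eta_k=dy_k\wedge\eta_k'
\]
with $\eta_k'$ regular. The right side vanishes on subvarieties of $\{y_k=0\}$. The left side vanishes on all other subvarieties lying over $s$.

\emph{Step 4: conclusion.}
Let $q\colon W'\to V^\sharp$ be the functorial resolution, to which all vector fields lift \cite[Section 4]{GKK}. For a function $h$ on $V^\sharp$, the vector field defined by $\iota_\xi\sigma^\sharp=dh$ extends by normality and lifts to $W'$. Consequently
\[
\ker\sigma^\sharp_w\subset\ker dq_w\qquad\text{for all }w\in W'.
\]
Let $\Lambda$ be a component of $V^\sharp_s$, and let $w$ be a general point of a subvariety $\Lambda'\subset W'$ dominating it. Step 3 and a common resolution show that $\Lambda'$ is isotropic. Thus
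\[
n\leq\dim\Lambda\leq\tfrac12\operatorname{rank}\sigma^\sharp_w\leq n .
\]
This gives the dimension. It also shows that $\sigma^\sharp_w$ is nondegenerate. But $(\sigma^\sharp)^n$ generates $K_{V^\sharp}$ and $V^\sharp$ is terminal, so this form vanishes on every exceptional divisor of $q$. The preimage of the singular locus is a union of such divisors. Hence $q(w)$ is a smooth point.
\end{proof}

\begin{proposition}\label{prop:orbit}
Let $X$ be $D$-factorial, and suppose that the unipotent part of $G_s$ has dimension at most $1$. Then every component $F$ of $X_s$ is the closure of the orbit of a multidegree contained in $X$.
\end{proposition}

\begin{proof}
We keep the notation of the previous proof. The order of vanishing along $F$ is a valuation $v$ of log discrepancy $n$. Its centre on the smooth variety $M$ lies in $M_s$, so it has codimension at least $n$. Therefore $v$ is the order of vanishing along a component of $M_s$. In particular, each $\xi\in\g$ with $\xi(s)\neq0$ induces a nonzero derivation of the residue field of $v$.

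Suppose the general point of $F$ has a stabiliser of positive dimension. Stabilisers are affine, and $G_s$ has only countably many connected affine subgroups. So one nontrivial such subgroup fixes $F$ pointwise, and some $\xi$ with $\xi(s)\ne0$ vanishes along $F$.

The bundles $\OO_X(ND_\lambda)$ define a $T$-torsor over $X$ on which $\widehat\g$ acts. Over $F$, a lift $\widehat\xi$ of $\xi$ is given by a morphism $F\to\operatorname{Lie}T$. This is constant because $F$ is proper. After subtracting the constant, $\widehat\xi$ vanishes along a component $\Lambda$ of $V^\sharp_s$ lying over $F$.

Let $B$ be the linear part of $\widehat\xi$ at a general point of $\Lambda$. Differentiating $\iota_{\widehat\xi}\sigma^\sharp=\alpha(\widehat\xi)$ gives
\[
\sigma^\sharp(Bu,w)-\sigma^\sharp(Bw,u)=d\alpha(\widehat\xi)(u,w).
\]
For $w$ tangent to $\Lambda$, both $Bw$ and the right side vanish. Since $\Lambda$ is Lagrangian, $Bu$ is tangent to $\Lambda$ for every $u$. So, generically along $F$, the field $\xi$ maps $I_F^k$ into $I_F^{k+1}$ for all $k\geq0$. It then acts trivially on the residue field of $v$, a contradiction.

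Thus $\xi_1,\dots,\xi_g$ are independent at a general point $x\in F$. By \eqref{eq:vol}, $X\to S$ is smooth at $x$. Take an \'etale local section through $x$. Its generic value is a line bundle, which extends to a line bundle $L$ on the smooth variety $C$. Translating the section gives a morphism $G\cdot L\to X$. Near $s$ it is \'etale and birational, hence an open immersion.
\end{proof}

\section{Support theorems for birational maps}

\begin{lemma}\label{lem:support}
Let $X$ be a minimal model, and let $E\subset M\times_SX$ be an irreducible $G$-invariant closed subvariety of dimension at least $\dim M-1$. Suppose that the components of the general fibre of $E$ over its image in $M$ are null.

Let $c$ be the codimension of the image of $E$ in $S$, and $s$ a general point of this image. Let $z$ and $z'$ be the dimensions of the images of $E_s$ in $M_s$ and $X_s$. Then
\begin{equation}\label{eq:support}
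(g-z)+(g-z')+(c-\delta)\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\dim E_s\geq g+c-1$. So a component $\Phi$ of the general fibre has dimension at least $g+c-1-z$. The set $G_s\cdot\Phi$ lies in the image of $E_s$. Now apply Lemma~\ref{lem:null}.
\end{proof}

Note that $c-\delta=(c-\Delta)+(\gamma-1)$. By Lemma~\ref{lem:family}(ii), it is nonnegative, and it vanishes only for irreducible nodal curves. If it is at most $1$, then $C_s$ is irreducible or is nodal with two components, and Proposition~\ref{prop:orbit} applies.

\begin{proposition}\label{prop:morphism}
Let $X$ be $D$-factorial. Suppose that, at every nodal curve with two components, each multidegree contained in $X$ is contained in $M$. Then $M\dashrightarrow X$ is a morphism.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the normalised graph. If $\Gamma\to M$ is not an isomorphism, it has an exceptional divisor, because $M$ is smooth. The image $E$ of this divisor in $M\times_SX$ is $G$-invariant, since $G$ has connected fibres. The fibres of $\Gamma\to M$ have vanishing $H^1$, so \eqref{eq:support} holds. By Proposition~\ref{prop:equi}, all three of its summands are nonnegative.

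If $z'=g$, then $E_s$ dominates a component of $X_s$. By Proposition~\ref{prop:orbit}, this component comes from a multidegree contained in $X$. That multidegree is contained in $M$, by hypothesis or because $C_s$ is irreducible. So $M$ and $X$ are isomorphic along its orbit, and our divisor cannot be exceptional.

If $z'<g$, then $z=g$ and $C_s$ is irreducible and nodal. Now $E_s$ dominates $M_s$. By Proposition~\ref{prop:orbit}, $X$ contains the unique multidegree, and we reach the same contradiction.
\end{proof}

Let $L$ be a line bundle on a nodal fibre, and let $\nu$ be the normalisation of a non-separating node $x$. The kernels of the surjections $\nu_*\nu^*L\to\mathbb C_x$ form a $\PP^1$, which we call a \emph{ruling}. A ruling that lies in $M$ deforms with $L$ and with the curve, as long as the node persists. These deformations sweep out a divisor of $M$. By rigidity, no morphism from $M$ to a minimal model contracts a ruling.

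By a \emph{vine orbit} we mean the closure in $M$ of the orbit of a line bundle on a vine curve under the maximal torus of $G_s$.

\begin{proposition}\label{prop:contraction}
Let $\psi\colon M\to X$ and $\psi'\colon M\to X'$ be morphisms to minimal models, with $\psi$ projective. Suppose that $\psi'$ contracts to a point every vine orbit that $\psi$ contracts to a point. Then $\psi'$ factors through $\psi$.
\end{proposition}

\begin{proof}
Since $X$ is klt, the fibres of $\psi$ are rationally chain connected \cite{HM}. So it suffices to show that $\psi'$ contracts each rational curve contracted by $\psi$.

Take a counterexample $u\colon\PP^1\to M$ of least degree with respect to a $\psi$-ample bundle. Let $R$ be a component of $\operatorname{Hom}(\PP^1,M)$ through $u$. Since $K_M$ is trivial, $\dim R\geq\dim M$. By rigidity, all members of $R$ are counterexamples of the same degree.

Only finitely many of these curves pass through two given distinct points. Otherwise bend-and-break, applied in a fibre of $\psi$, degenerates them to a connected cycle of rational curves of smaller degree. That cycle is contracted by $\psi'$, which contradicts rigidity.

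So the closure $E\subset M\times_SM$ of the set of pairs $(u(0),u(\infty))$ has dimension at least $\dim M-1$. It is symmetric and $G$-invariant. A component $\Phi$ of its fibre over a general point $y$ of the first projection is dominated by some $R'\times\PP^1$, with $R'\times\{0\}$ mapping to $y$. Hence $\Phi$ is null, and \eqref{eq:support} gives $z=z'=g$ and $c-\delta\leq1$.

Thus curves contracted by $\psi$ cover a component of $M_s$. Since $\dim X_s\geq g$, the fibre $M_s$ is reducible. So $C_s$ is nodal with two components, $c=\delta+1$, and $\dim\Phi\geq\delta$.

The point $y\in\Phi$ is a line bundle. By Lemma~\ref{lem:null}, $\Phi$ is the closure of its orbit under the maximal torus. If a component of $C_s$ had a node, then $\Phi$ would contain the corresponding ruling, along which the numbers $\chi(I_Y)$ are constant. This is impossible, as $\psi$ contracts $\Phi$. So $\Phi$ is a vine orbit, and $\psi'$ contracts it. But $\Phi$ is swept out by members of $R$, a contradiction.
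\end{proof}

\section{Correspondence with V-stability conditions}

\subsection{Vine curves}

\begin{proposition}\label{prop:vine}
Let $C_o$ be nodal with at most two components, and let $X$ be a minimal model. Then $X\cong\Jb(\s)$ near $o$ for some $\s$. If $C_o$ is irreducible, or if its two components meet once, all minimal models agree near $o$.

Suppose instead that $C_o=Y\cup Y^c$ with $e=Y\cdot Y^c\geq2$. Then:
\begin{enumerate}
\item[(a)] The pair $(\s_Y,\s_{Y^c})$ is unique.
\item[(b)] If $Y$ is degenerate, then $X$ is neither smooth nor $D$-factorial.
\item[(c)] Let $\Jb(\ft)\to X$ be a morphism from a fine model on which $D_\lambda$ is nef over $X$, with $\lambda_Y\neq0$. Then $\ft_Y=\s_Y+1$ if $Y$ is $\s$-degenerate and $\lambda_Y>0$. Otherwise $\ft_Y=\s_Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde X\to X$ be a $D$-factorial model. If $C_o$ is irreducible or $e=1$, a fine classical $M$ contains every multidegree. Indeed, for $e=1$ we may twist by the divisor of $C$ swept out by $Y$. Proposition~\ref{prop:morphism} gives a morphism $M\to\widetilde X\to X$. It is an isomorphism by Proposition~\ref{prop:contraction}, applied with $\psi'=\mathrm{id}$.

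Let $e\geq2$, and label multidegrees by $k=\chi(L_Y)$. Distinct multidegrees contained in $\widetilde X$ have disjoint orbits. Otherwise the two open immersions would have the same image near the fibre. We would then get line bundles on $C$ with different multidegrees that agree on the generic fibre. This is impossible, because the fibres over points of codimension one are integral.

We claim that two multidegrees contained in $\widetilde X$ differ by less than $e$. If not, write their difference as $a_1+\dots+a_e$ with $a_i\geq1$. Choose a common multiple $N$ of the $a_i$. Take a one-parameter smoothing in which the nodes of $Y\cap Y^c$ have equations $xy=\tau^{N/a_i}$. Then $NY$ is Cartier, and twisting by it changes $k$ by $\pm\sum a_i$. So one generic point has limits in both orbits, contradicting separatedness.

We may assume that the locus of reducible curves in $S$ is irreducible. Containing a multidegree is an open condition, so all multidegrees that occur lie in one interval $[\ft_Y,\ft_Y+e-1]$. Put $\ft_{Y^c}=\chi+1-\ft_Y$. Then $M=\Jb(\ft)$ is fine and classical, and it contains these multidegrees. Proposition~\ref{prop:morphism} gives a projective morphism $\psi\colon M\to\widetilde X\to X$.

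A vine orbit with $k$ in the interior of the interval contains a ruling, so $\psi$ does not contract it. The vine orbits with $k=\ft_Y$ are the spaces $\PP^{e-1}$ of nonsplit extensions
\[
0\to L_{Y^c}(-Y\cap Y^c)\to I\to L_Y\to0 .
\]
They form a connected family $P_Y$, and $D_\lambda$ has degree $\lambda_{Y^c}=-\lambda_Y$ on their lines. The other end of the interval gives a family $P_{Y^c}$, on whose lines $D_\lambda$ has degree $\lambda_Y$.

Choose $\widetilde X$ so that some $D_\lambda$ with $\lambda_Y>0$ is nef over $X$. Then $\psi$ does not contract $P_Y$. If it does not contract $P_{Y^c}$ either, Proposition~\ref{prop:contraction} gives $X=M$. Otherwise $\psi$ contracts the same vine orbits as $M\to\Jb(\ft_Y-1,\ft_{Y^c})$, and the same proposition identifies the two targets.

The multidegrees contained in $\Jb(\s)$ are those with
\[
\chi-\s_{Y^c}<k<\s_Y+e .
\]
This set is nonempty, which proves (a). In the degenerate case, $\psi$ is small and contracts a curve on which $D_\lambda$ has nonzero degree, which proves (b).

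For (c), if $Y$ is nondegenerate then $X$ is smooth, so the small morphism is an isomorphism. Otherwise $\Jb(\ft)$ contains the multidegrees of $X$, so $\ft$ is $(\s_Y+1,\s_{Y^c})$ or $(\s_Y,\s_{Y^c}+1)$. The morphism contracts $P_{Y^c}$ in the first case and $P_Y$ in the second. The sign of $\lambda_Y$ decides between them.
\end{proof}

\begin{definition}\label{def:sX}
Let $X$ be a minimal model. By (a), the integers of Proposition~\ref{prop:vine} are locally constant on the vine curves with $Y\cdot Y^c\geq2$. When $Y\cdot Y^c=1$, we assign the value $\lceil\chi/2\rceil$. By Lemma~\ref{lem:family}(iii), these values extend uniquely to a locally constant function $\s(X)$ on $\VV_2$.
\end{definition}

\subsection{Triangles}

\begin{proposition}\label{prop:triangle}
The function $\s(X)$ is a V-stability condition.
\end{proposition}

\begin{proof}
The first axiom holds by construction. By Lemma~\ref{lem:family}(iii), it suffices to check the second at a nodal curve $C_o$ with three smooth components $Y_1,Y_2,Y_3$ that meet pairwise. Let $t_e$ be the smoothing parameters of its nodes. Let $S^\circ$ be the locus where at most one $t_e$ vanishes. Over $S^\circ$ the curves are irreducible, so $X=M$ there.

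Assume first that $X$ is $D$-factorial, and fix a closed point $x\in X_o$.

\emph{Step 1: $X$ is toroidal.}
The map $M\to S$ is locally given by equations $t_e=u_e$ or $t_e=u_ev_e$ in independent coordinates \cite{CMKV}. Let $B$ be the divisor $\prod t_e=0$. The bundle $\Omega_M(\log B)$ is an extension of trivial bundles, because $\g$ trivialises the relative logarithmic tangent bundle.

Let $V$ be an affine \'etale neighbourhood of $x$. On a resolution of $V$ dominating $M$, this extension splits, since $H^1(\OO)=0$. Hence $\Omega_V^{[1]}(\log B)$ is free. The pair $(V,B)$ is log canonical, being crepant to $(M,B)$. Bergner's theorem \cite{Be} states that a log canonical pair with locally free logarithmic tangent sheaf is toroidal.

By Artin approximation, we may assume that $(V,B)$ is \'etale over an affine toric pair, with $x$ over the closed orbit. Each $t_e$ is then a monomial times a unit. So the branches of $B$ over $t_e=0$ correspond to the rays of a face of the cone. The general point of the associated stratum lies over $S^\circ$. Hence there are at most two such branches.

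Let $\widetilde V\to V=\widetilde V/\!\!/H$ be the pullback of the Cox presentation of the toric variety. The variety $\widetilde V$ is smooth, and on it $t_e=u_e$ or $t_e=u_ev_e$ in independent coordinates. Let $\tilde x$ be the $H$-fixed point over $x$.

\emph{Step 2: near $x$, the space $X$ is open in a fine compactified Jacobian.}
Pull back the universal sheaf over $S^\circ$, and let $\mathcal F$ be its reflexive extension to $C\times_S\widetilde V$. This space is smooth except along the loci $a=b=u_e=v_e=0$, where it has the equation $ab=u_ev_e$.

Along such a locus, $\mathcal F$ is \'etale locally the $k$-th reflexive power of the ideal $(a,u_e)$, for a constant $k\in\ZZ$. Whether it is flat over $\widetilde V$ with torsion-free fibres depends only on $k$. This property holds at the general point of the locus, which lies over $S^\circ$. So $\mathcal F$ is a flat family of rank $1$ torsion-free sheaves.

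Suppose $\mathcal F_{\tilde x}$ is not simple. Then, for some $i$, it fails to be invertible at every node of $Y_i\cap Y_i^c$. The same holds along the locus where $u_e=v_e=0$ for all these nodes. A general point of this locus lies over a vine curve. There $X$ is fine, by Proposition~\ref{prop:vine}(b). The pullback of its universal sheaf is reflexive and agrees with $\mathcal F$ in codimension one, so it equals $\mathcal F$. Its fibres are simple, a contradiction.

Choose a fine classical $M'$ containing $\mathcal F_{\tilde x}$. The $H$-invariant rational map $\widetilde V\dashrightarrow M'$ is regular at $\tilde x$, so it descends to a morphism near $x$. Thus $X\dashrightarrow M'$ is regular at $x$. It is small and $M'$ is smooth, so by purity it is an open immersion near $x$.

\emph{Step 3: counting multidegrees.}
Put $e_{ij}=Y_i\cdot Y_j$, $e_i=Y_i\cdot Y_i^c$ and $\epsilon=e_{12}+e_{13}+e_{23}$. Take an arc through $o$ over which the total space of the curve is regular. The multidegrees fall into
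\[
\kappa=e_{12}e_{13}+e_{12}e_{23}+e_{13}e_{23}
\]
classes modulo twisting by components.

By properness and Step 2, the limit in $X$ of a line bundle on the generic fibre is a torsion-free sheaf. It is invertible, because the surface is regular. So $X$ contains at least $\kappa$ multidegrees at $o$. Each of them is also contained in $X$ at the nearby vine curves. Writing $\s=\s(X)$ and $r=\sum\s_{Y_i}-\chi$, we get
\[
0\leq\chi(L_{Y_i})-\s_{Y_i}\leq e_i-1,\qquad\sum_i\bigl(\chi(L_{Y_i})-\s_{Y_i}\bigr)=\epsilon-r .
\]
Therefore $a_{\epsilon-r}\geq\kappa$, where $\sum a_jq^j=\prod_i(1+q+\dots+q^{e_i-1})$. This polynomial is symmetric and unimodal of degree $2\epsilon-3$, and
\[
a_{\epsilon-2}=\binom\epsilon2-\sum_{i<j}\binom{e_{ij}}2=\kappa,\qquad
a_{\epsilon-3}=\binom{\epsilon-1}2-\sum_{i<j}\binom{e_{ij}-1}2=\kappa-2 .
\]
Hence $r\in\{1,2\}$, which is the second axiom in the $D$-factorial case.

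\emph{Step 4: the general case.}
Let $X$ be arbitrary. Choose $\lambda$ with all $\lambda_{Y_i}\neq0$, and a $D$-factorial model on which $D_\lambda$ is nef over $X$. By Step 3 and Proposition~\ref{prop:vine}(c),
\[
r+\#\{i:Y_i\text{ is degenerate and }\lambda_{Y_i}>0\}\in\{1,2\}.
\]
Every non-constant pattern of signs of the $\lambda_{Y_i}$ occurs. If one subcurve is degenerate, the count takes the values $0$ and $1$, so $r=1$. If exactly two are, it takes three values, which is impossible. If all three are, it takes the values $1$ and $2$, so $r=0$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lem:small}, it remains to prove $(3)\Rightarrow(1)$. Let $X$ be a minimal model and put $X'=\Jb(\s(X))$. We show that the birational map $X\dashrightarrow X'$ is an isomorphism, which can be checked on charts. By Proposition~\ref{prop:vine}, it is one over the open set $U$ of nodal curves with at most two components.

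Apply the same sequence of modifications $[D_\lambda]$ to $X$ and $X'$. We obtain $D$-factorial models $\widetilde X$ and $\widetilde X'$ that agree over $U$. The V-stability condition $\s(\widetilde X)$ is nondegenerate whenever $Y\cdot Y^c\geq2$. When $Y\cdot Y^c=1$, change its value to $0$ if $p_1\in Y$ and to $\chi+1$ otherwise. Such subcurves never occur in the second axiom. So we obtain a fine V-compactified Jacobian $M$, which agrees with $\widetilde X$ and $\widetilde X'$ over $U$.

Cover $M$ by finitely many affine open subsets, whose complements are divisors $H_i$. Modify $\widetilde X$ and $\widetilde X'$ further so that all $H_i$ become $\QQ$-Cartier. Nothing changes over $U$, where both spaces are smooth. Proposition~\ref{prop:morphism} now gives morphisms $M\to\widetilde X$ and $M\to\widetilde X'$. They are small, so each $H_i$ is a pullback under both. But every complete curve in $M$ has positive degree on some $H_i$. Hence both morphisms are finite, and therefore isomorphisms.

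We have obtained projective morphisms $M\to X$ and $M\to X'$ that agree over $U$. Applying Proposition~\ref{prop:contraction} in both directions gives $X\cong X'$.

This shows that $\s(X)$ determines $X$, and Proposition~\ref{prop:vine}(a) gives the converse. If no $Y$ with $Y\cdot Y^c\geq2$ is degenerate, then over each chart $X$ is isomorphic to a fine model, so it is smooth. Otherwise it is singular by Proposition~\ref{prop:vine}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The connected components of $\VV_2$ are indexed by the degree $k\in\{1,\dots,d-1\}$ of $Y$. Given a V-stability condition, put $h_k=\s_k$ in the degenerate case and $h_k=\s_k-\frac12$ otherwise. Extend $h$ to $\ZZ$ by $h_0=0$ and $h_{k+d}=h_k+\chi$.

The first axiom says that $h_{-k}=-h_k$. Every decomposition of $d$ into three positive parts is realised by a curve. So the second axiom gives, for all integers $k$ and $l$,
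\[
|h_{k+l}-h_k-h_l|\leq\tfrac12,
\]
and the left side is zero if $h_k\in\ZZ$. Since $h_{dk}=k\chi$, it follows that $|h_k-k\chi/d|<\frac12$, and that $h_k=k\chi/d$ when $h_k\in\ZZ$. In both cases $\s_k=\lceil k\chi/d\rceil$, which is slope semistability.

By Theorem~\ref{thmA}, the minimal model is therefore unique. It is smooth exactly when no $k\chi/d$ with $0<k<d$ is an integer, that is, when $\gcd(d,\chi)=1$. Otherwise a crepant resolution would be a second minimal model.
\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[BM]{BM} A.~Bayer, E.~Macr\`i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. 198 (2014).
\bibitem[Be]{Be} H.~Bergner, \emph{On the Lipman--Zariski conjecture for logarithmic vector fields on log canonical pairs}, Ann. Inst. Fourier 71 (2021), arXiv:1712.04052.
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
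\bibitem[CMKV]{CMKV} S.~Casalaina-Martin, J.~Kass, F.~Viviani, \emph{The local structure of compactified Jacobians}, Proc. Lond. Math. Soc. 110 (2015).
\bibitem[DH]{DH} S.~Diaz, J.~Harris, \emph{Ideals associated to deformations of singular plane curves}, Trans. Amer. Math. Soc. 309 (1988).
\bibitem[FGS]{FGS} B.~Fantechi, L.~G\"ottsche, D.~van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. 8 (1999).
\bibitem[Fa]{Fa} M.~Fava, \emph{On a combinatorial classification of fine compactified universal Jacobians}, arXiv preprint (2024).
\bibitem[FPV1]{FPV1} M.~Fava, N.~Pagani, F.~Viviani, \emph{A new class of compactified Jacobians for families of reduced curves}, arXiv:2505.08609.
\bibitem[FPV2]{FPV2} M.~Fava, N.~Pagani, F.~Viviani, \emph{A complete theory of smoothable compactified Jacobians of nodal curves}, arXiv:2412.03532.
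\bibitem[FPV3]{FPV3} M.~Fava, N.~Pagani, F.~Viviani, \emph{A complete classification of modular compactifications of the universal Jacobian}, arXiv:2603.05455.
\bibitem[FM]{FM} J.~Feusi, S.~Molcho, \emph{Birational classification of orbifold compactified Jacobians}, arXiv:2605.03835.
\bibitem[GKK]{GKK} D.~Greb, S.~Kebekus, S.~Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010).
\bibitem[GKKP]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs, T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[HM]{HM} C.~Hacon, J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. 138 (2007).
\bibitem[Ka]{Ka} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[Ke]{Ke} S.~Kebekus, \emph{Pull-back morphisms for reflexive differential forms}, Adv. Math. 245 (2013).
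\bibitem[Kim]{Kim} Y.-J.~Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193.
\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{N\'eron models, minimal models, and birational group actions}, arXiv:2502.13800.
\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[Mar]{Mar} E.~Markman, \emph{Spectral curves and integrable systems}, Compos. Math. 93 (1994).
\bibitem[Mat]{Mat} D.~Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).
\bibitem[MRV]{MRV} M.~Melo, A.~Rapagnetta, F.~Viviani, \emph{Fine compactified Jacobians of reduced curves}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[Mu]{Mu} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).
\bibitem[Ngo]{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
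\bibitem[PT]{PT} N.~Pagani, O.~Tommasi, \emph{Stability conditions for line bundles on nodal curves}, arXiv preprint (2023).
\bibitem[Vi]{Vi} F.~Viviani, \emph{On a new class of fine compactified Jacobians of nodal curves}, arXiv preprint (2023).
\bibitem[Vi2]{Vi2} F.~Viviani, \emph{On the projectivity of compactified universal Jacobians}, arXiv:2608.21994.
\bibitem[Wi]{Wi} J.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991).
\end{thebibliography}

\end{document}
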